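# The Harish-Chandra–Itzykson–Zuber integral up to its first phase transition, with applications to Schur polynomials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the asymptotics, to all orders in $1/N$, of the Harish-Chandra–Itzykson–Zuber integral for matrices of any rank whose spectra may both have gaps and atoms. Under a mild condition at the ends of the spectra, the topological expansion holds for all couplings below a critical value. This value is the blow-up time of a marginal problem for Liouville's equation, and zeros of the integral reach the real axis there. It is infinite unless thin parts of the two spectra occur at the same quantile. As an application we expand normalized Schur polynomials with any number of nontrivial variables.

## 1. Introduction

### 1.1. Overview

Gorin and Panova [GP] found the asymptotics of normalized Schur polynomials with a fixed number of variables different from $1$. They noted that their method does not reach a number of variables growing with $N$. That problem amounts to the study of
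$$I_N(t)=\int_{U(N)}\exp\big(tN\operatorname{Tr}A_NUB_NU^*\big)\,dU$$
for Hermitian matrices $A_N,B_N$ of large rank.

After affine changes we may assume that both spectra lie in $[0,1]$ and that $t\ge0$. We assume that the empirical spectral measures $\mu_N,\nu_N$ converge weakly to $\mu,\nu$. Put $Q=[0,1]^2$.

For $N\ge d$, the coefficient of $t^d$ in $N^{-2}\log I_N(t)$ is a polynomial in the moments of $\mu_N,\nu_N$ and a rational function of $N^{-2}$, regular at $0$. Expanding it gives a formal identity
$$\log I_N=\sum_{g\ge0}N^{2-2g}F_g(t;\mu_N,\nu_N),$$
where $F_g$ is a generating series of monotone Hurwitz numbers of genus $g$ [C, GGN]. We determine how far along the real axis this expansion is valid.

**Problem $\mathrm P(\mu,\nu,t)$.** Find a function on $Q$ of the form
$$\kappa(x,y)=\frac{\Phi'(x)\Psi'(y)}{(1-t\Phi(x)\Psi(y))^2},\qquad \Phi,\Psi\in C^1,\quad \Phi',\Psi'>0,\quad t\Phi\Psi<1,\tag{1.1}$$
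such that
$$\int\kappa(x,y)\,d\nu(y)=1\ \text{ for all }x\in[0,1],\qquad\int\kappa(x,y)\,d\mu(x)=1\ \text{ for all }y\in[0,1].$$

Formula (1.1) is Liouville's solution of $\partial_x\partial_y\log\kappa=2t\kappa$. We show that the problem has at most one solution $\kappa_t$. Let $t_c\in(0,\infty]$ be the supremum of those $T$ for which it is solvable on $[0,T]$.

Call $(x,y)\in Q$ *aligned* if $x$ and $y$ are quantiles of the same order, that is, $\mu[0,x)\le\nu[0,y]$ and $\nu[0,y)\le\mu[0,x]$. Call it *solid* if one of the following holds.

- (a) $\displaystyle\int\frac{d\mu(s)}{|x-s|}+\int\frac{d\nu(s)}{|y-s|}=\infty$.
- (b) $x=y\in\{0,1\}$, and for some $c>0$ both measures give mass at least $c\ell^{3/2}$ to $[x-\ell,x+\ell]$ for all $\ell\le1$.

**Assumption.** The support of $\nu$ contains $0$ and $1$, and every aligned point of $[0,1]\times\{0,1\}$ is solid.

This concerns only the ends of the spectra. It holds, for instance, if each measure has an atom, a hard edge or a square-root edge at $0$ and at $1$.

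**Theorem 1.1.** *Under the Assumption, let $T<t_c$. There is a complex neighborhood of $[0,T]$ on which, for large $N$, the integral $I_N$ has no zeros and the series $F_g(t;\mu_N,\nu_N)$ continue analytically. On this neighborhood, for every $L$,*
$$\log I_N(t)=\sum_{g=0}^{L-1}N^{2-2g}F_g(t;\mu_N,\nu_N)+O(N^{2-2L}),$$
*and $F_g(t;\mu_N,\nu_N)\to F_g(t;\mu,\nu)$, both uniformly. For $t\in[0,T]$,*
$$(t\partial_t)^2F_0(t;\mu,\nu)=t\iint xy\,\kappa_t(x,y)\,d\mu(x)\,d\nu(y).\tag{1.2}$$

**Theorem 1.2.** *Under the Assumption:*

1. *If every aligned point is solid, then $t_c=\infty$.*
2. *If $t_c<\infty$, there is a sequence of pairs of matrices of growing size, with spectra in $[0,1]$ and limits $\mu,\nu$, whose integrals have zeros converging to $t_c$.*

For example, let each measure consist of finitely many atoms and intervals, with convex hull $[0,1]$. Suppose the densities are positive and continuous inside the intervals, and the ends are as above. Then there is no phase transition at any coupling, unless a gap of $\mu$ and a gap of $\nu$ have the same mass to their left.

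The exception does occur. For $\mu=\nu=\frac12(\delta_0+\delta_1)$ one finds $\kappa_t(0,1)=1-t/2$, and $t_c=2$.

We do not describe the asymptotics at or beyond $t_c$. The Assumption also excludes the transition caused by an outlier of one matrix facing a soft edge of the other [GM].

### 1.2. Our method

We let the multiplicities of the eigenvalues vary. The second difference of $\log I_N$ under the insertion of a pair of eigenvalues $(x,y)$ is the logarithm of a finite-$N$ version of $\kappa(x,y)$. The argument has four steps.

1. This function satisfies exact identities (Section 3), one of which is a discrete elliptic equation in the multiplicities.
2. A maximum principle for that equation gives convergence to $\kappa_t$ once one cross-ratio is bounded. We prove this bound for $t<t_c$.
3. A linearized version of the same principle carries the convergence to complex couplings and so excludes zeros.
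4. Markov's inequality for polynomials turns the absence of zeros into the expansion.

### 1.3. Application: Schur polynomials

Let $S_\lambda(x)=s_\lambda(x_1,\dots,x_N)/s_\lambda(1^N)$. In Corollary 6.1 we expand $\log S_\lambda(x)$ to all orders for signatures with a piecewise Lipschitz profile. Jumps of the profile are allowed, as they are in [GP]. The result holds for arbitrary positive $x_i$ in a compact set if $o(N)$ of them differ from $1$. It also holds with all $N$ variables nontrivial, under a condition at the jumps of the profile.

### 1.4. Comparison with other approaches

The order $N^2$ term was predicted by Matytsin [Ma] and established by Guionnet and Zeitouni [GZ]. Finite rank is treated in [GM, GP]. For small coupling, the expansion is due to Guionnet and Novak [GN] for real parameters and to Novak [N] for complex ones.

At large coupling, Huang [H] analyzes the associated nonintersecting Brownian bridges when $\nu$ has connected support and is sufficiently regular. He also surveys the Riemann–Hilbert approach to atomic spectra, which had been carried through for two atoms on each side; see [DK] for the transition in that case. A numerical scheme for the leading term is given in [MM].

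Several ingredients are borrowed.

- The Toda structure of $I_N$ is described in [ZJ], and the system in Proposition 3.2 is of the isomonodromic type of [JMMS].
- For uniform $\mu,\nu$, Problem P describes the Mallows limit of Starr [St].
- Differencing a convex elliptic equation twice is the idea behind the Evans–Krylov theorem, and Lemma 5.4 is a compactness argument of the kind used in [Sa].
- The use of Markov's inequality comes from the polynomial method of [CGTV].

## 2. Definitions and problem setup

A *configuration* $\mathbf m=(a;b)$ is a pair of multisets in $[0,1]$ of the same size $n$. Its empirical measures are $\mu_{\mathbf m},\nu_{\mathbf m}$. For $\tau\in\mathbb C$, the Harish-Chandra formula reads
$$J(\mathbf m):=\int_{U(n)}e^{\tau\operatorname{Tr}aUbU^*}dU=\frac{\prod_{k<n}k!}{\tau^{n(n-1)/2}}\,\frac{\det[e^{\tau a_ib_j}]}{\Delta(a)\Delta(b)}.$$
Thus $I_N(t)$ corresponds to $\tau=tN$. We keep $\tau$ fixed when the size changes.

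For $e=(x,y)\in Q$, the configuration $\mathbf m+e$ has $x$ added to $a$ and $y$ added to $b$. Write $e_{ij}=(a_i,b_j)$. Let $B_R(\mathbf m)$ be the set of configurations reached by at most $R$ additions or deletions of pairs. Let $\mathcal U_\varepsilon$ be the set of configurations with $n\ge1/\varepsilon$ whose empirical measures are within Wasserstein distance $\varepsilon$ of $\mu$ and $\nu$.

Define
$$u_{\mathbf m}(e)=\frac{J(\mathbf m+e)}{J(\mathbf m)},\qquad v_{ij}=\frac{J(\mathbf m-e_{ij})}{J(\mathbf m)},\qquad\kappa_{\mathbf m}(e)=\frac{u_{\mathbf m+e}(e)}{u_{\mathbf m}(e)},$$
$$\pi_{ij}=u_{\mathbf m}(e_{ij})\,v_{ij}=\kappa_{\mathbf m-e_{ij}}(e_{ij}),\qquad\theta_{\mathbf m}=\frac{\tau}{n+1}.$$
We omit the subscript $\mathbf m$ when it is clear.

For $\tau>0$ all these quantities are positive. We then let $\rho_{\mathbf m}$ be the measure $\theta\kappa_{\mathbf m}\,dx\,dy$ on $Q$, and put $X(\mathbf m)=\rho_{\mathbf m}(Q)$.

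The *cross-ratio* of a function $h$ over $[x,x']\times[y,y']$ is $\frac{h(x,y)h(x',y')}{h(x,y')h(x',y)}$. We use two symmetries: exchanging $a$ and $b$, and the reflection $(a;b)\mapsto(1-a;1-b)$. Both preserve $\kappa$ and $\pi$.

## 3. Exact formulas

The identities below hold wherever the values of $J$ involved are nonzero. We derive them for distinct points and extend them by continuity.

**Proposition 3.1.** *For $e_0=(x_0,y_0)$,*
$$\partial_x\partial_y\log u_{\mathbf m}=\theta\kappa_{\mathbf m},\qquad\frac{u_{\mathbf m+e_0}(x,y)}{u_{\mathbf m}(x,y)}=\frac{1-\exp\big(-\int_{x_0}^x\int_{y_0}^y\theta\kappa_{\mathbf m}\big)}{\theta(x-x_0)(y-y_0)}.\tag{3.1}$$
*Moreover,*
$$\frac1n\sum_j\pi_{ij}=\frac1n\sum_i\pi_{ij}=1,\qquad(\tau\partial_\tau)^2\log J=\frac\tau n\sum_{i,j}a_ib_j\pi_{ij}.\tag{3.2}$$

*Proof.* With $e=(x,y)$, the Desnanot–Jacobi identity gives
$$\theta(x-x_0)(y-y_0)\,J(\mathbf m+e+e_0)J(\mathbf m)=J(\mathbf m+e)J(\mathbf m+e_0)-J(\mathbf m+(x,y_0))J(\mathbf m+(x_0,y)).$$
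Letting $e_0\to e$ gives the first formula in (3.1), and the second then follows. In particular $\partial_{a_i}\partial_{b_j}\log J=\frac\tau n\pi_{ij}$. Now (3.2) follows from
$$\sum_j\partial_{b_j}\log J=\tau\sum_ia_i,\qquad \tau\partial_\tau J=\sum_ia_i\partial_{a_i}J=\sum_jb_j\partial_{b_j}J.\qquad\square$$

Put
$$W_k(x,y)=\frac1n\sum_j\frac{u(x,b_j)\,v_{kj}\,u(a_k,y)}{u(x,y)}=\frac1n\sum_j\pi_{kj}\exp\Big(-\int_x^{a_k}\!\!\int_y^{b_j}\theta\kappa\Big).$$

**Proposition 3.2.** *We have*
$$\partial_x\log u=\tau y-\sum_k\frac{W_k-1}{a_k-x},\tag{3.3}$$
$$\tau\partial_\tau\log u=\tau xy+\sum_k(W_k-1),\qquad\tau\partial_\tau\log v_{ij}=n-\tau a_ib_j-\frac1n\sum_{k,l}\pi_{kl}\frac{v_{kj}v_{il}}{v_{ij}v_{kl}}.\tag{3.4}$$

*Proof.* Let $H$ be the inverse of the matrix $[e^{\tau a_ib_j}]$, and put
$$\ell_k(x)=\sum_je^{\tau xb_j}H_{jk},\qquad S(x,y)=e^{\tau xy}-\sum_k\ell_k(x)e^{\tau a_ky}.$$
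Let $P_a,P_b$ be the monic polynomials with roots $a$ and $b$. The Schur complement formula and Cramer's rule give
$$S=\frac{\tau^n}{n!}P_a(x)P_b(y)\,u(x,y),\qquad H_{ji}=\frac{(n-1)!}{\tau^{n-1}}\frac{v_{ij}}{P_a'(a_i)P_b'(b_j)}.$$
Differentiating the inverse matrix gives
$$\partial_{a_k}S=-\ell_k(x)S_x(a_k,y),\qquad\partial_{b_j}\ell_k(x)=H_{jk}S_y(x,b_j),\qquad\partial_{a_k}H_{ji}=-H_{jk}\ell_i'(a_k).$$
Translating $b$ by $s$ multiplies $\ell_k(x)$ by $e^{\tau s(x-a_k)}$. Hence
$$\tau(x-a_k)\ell_k(x)=\sum_jH_{jk}S_y(x,b_j),\tag{3.5}$$
and therefore $\partial_{a_k}\log u=(W_k-1)/(a_k-x)$. Combine this with
$$\Big(\partial_x+\sum_k\partial_{a_k}\Big)\log u=\tau y,\qquad\tau\partial_\tau u=\Big(x\partial_x+\sum_ka_k\partial_{a_k}\Big)u.$$
This gives (3.3) and the first equation in (3.4).

In the same way,
$$\tau\partial_\tau H_{ji}=-\tau a_ib_jH_{ji}-\sum_kH_{jk}(a_k-a_i)\ell_i'(a_k).$$
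The derivative of (3.5) gives $(a_k-a_i)\ell_i'(a_k)=\tau^{-1}\sum_lH_{li}S_{xy}(a_k,b_l)-\delta_{ik}$. Substituting gives the second equation. $\square$

**Lemma 3.3.**

1. *If $\tau>0$ and $X\le M$ on $B_3(\mathbf m)$, then $|\log\kappa_{\mathbf m}|\le2M$.*
2. *Consider the derivative of $\log\kappa_{\mathbf m}(e)$ in a coordinate of $e$ or in a point of $\mathbf m$. It is an average of signed sums of at most three integrals of functions $\theta_{\mathbf m'}\kappa_{\mathbf m'}$ along segments of $Q$, with $\mathbf m'\in B_3(\mathbf m)$. The weights of the average are a row or column of the matrix $\pi$ of $\mathbf m+e$, divided by its size.*

*Proof.* Since $\kappa_{\mathbf m}(e)$ is an entry of the matrix $\pi$ of $\mathbf m+e$, it suffices to study $\pi_{ij}$ for a general configuration.

(1) The cross-ratio of $v$ in rows $i,k$ and columns $j,l$ equals that of $u_{\mathbf m-e_{ij}-e_{kl}}$. By (3.1), the cross-ratios of $\pi$ lie in $[e^{-2M},e^{2M}]$. Average the inequalities $e^{-2M}\pi_{il}\pi_{kj}\le\pi_{ij}\pi_{kl}\le e^{2M}\pi_{il}\pi_{kj}$ over $k,l$ and use (3.2).

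(2) By (3.2), $\sum_l\pi_{il}\,\partial_{a_k}\log\pi_{il}=0$. Hence
$$\partial_{a_k}\log\pi_{ij}=\frac1n\sum_l\pi_{il}\,\partial_{a_k}\Big[\log\frac{J(\mathbf m+e_{ij})}{J(\mathbf m+e_{il})}+\log\frac{J(\mathbf m-e_{ij})}{J(\mathbf m-e_{il})}\Big].$$
Each ratio compares two configurations that differ by moving one point between $b_l$ and $b_j$. Apply (3.1). Derivatives in the points of $b$ are symmetric. $\square$

## 4. The limiting problem

In this section $\mu,\nu$ are arbitrary probability measures on $[0,1]$.

**Lemma 4.1.** *Let $\kappa$ solve $\mathrm P(\mu,\nu,t)$. Let $\dot\kappa$ be the first variation of (1.1) along some $\dot\Phi,\dot\Psi\in C^1$. If $\int\dot\kappa\,d\nu\equiv0$ and $\int\dot\kappa\,d\mu\equiv0$, then $\dot\kappa=0$.*

*Proof.* For $t=0$ we have $\kappa\equiv1$, and $\dot\kappa$ is a function of $x$ plus a function of $y$. The claim is then clear.

Let $t>0$. The ranges of $\Phi$ and $1/(t\Psi)$ are disjoint arcs of the real projective line. After a Möbius map,
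$$t\kappa=\frac{\mathsf a'(x)\,\mathsf b'(y)}{(\mathsf a(x)+\mathsf b(y))^2}$$
with $\mathsf a,\mathsf b$ positive and increasing. Put
$$\mathsf x(z)=-\int\frac{\mathsf b'\,d\nu}{z+\mathsf b},\qquad\mathsf y(z)=\int\frac{\mathsf a'\,d\mu}{z-\mathsf a}.$$
The marginal conditions say that $\mathsf x(\mathsf a(x))-tx$ and $\mathsf y(-\mathsf b(y))-ty$ are constant.

We have $\mathsf x'\ne0$ for $\operatorname{Re}z\ge0$, since there $(z+\mathsf b)^{-2}$ is positive or has imaginary part of a fixed sign. Likewise $\mathsf y'\ne0$ for $\operatorname{Re}z\le0$. Varying the marginal conditions gives constants $c_1,c_2$ such that
$$\dot{\mathsf a}=V_1(\mathsf a),\quad V_1=\frac{c_1-\dot{\mathsf x}}{\mathsf x'},\qquad\qquad-\dot{\mathsf b}=V_2(-\mathsf b),\quad V_2=\frac{c_2-\dot{\mathsf y}}{\mathsf y'}.$$
Here $V_1$ is holomorphic on the closed right half-plane and $V_2$ on the closed left one.

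Consider $\omega=(\dot{\mathsf y}-c_2)\mathsf x'-(\dot{\mathsf x}-c_1)\mathsf y'$. In the right half-plane it equals $\mathsf x'\cdot(\dot{\mathsf y}+V_1\mathsf y'-c_2)$, and
$$\dot{\mathsf y}+V_1\mathsf y'=\int\frac{V_1(\mathsf a)+V_1'(\mathsf a)(z-\mathsf a)-V_1(z)}{(z-\mathsf a)^2}\,\mathsf a'\,d\mu$$
is holomorphic there. By symmetry $\omega$ is entire. It is $O(z^{-2})$ at infinity, so it vanishes.

Thus $V_1$ and $V_2$ glue to an entire function of growth $O(z^2)$, which is a quadratic polynomial. The variation is therefore an infinitesimal Möbius map, and it does not change $\kappa$. $\square$

**Proposition 4.2.** *Problem P has at most one solution. Solvability is an open condition in $(\mu,\nu,t)$ for the weak topology, and the solution depends continuously on the data in the uniform norm.*

*Proof.* Replacing $\Phi,\Psi$ by $\frac{\Phi-\Phi(0)}{1-t\Phi\Psi(0)}$ and $\frac{\Psi-\Psi(0)}{1-t\Phi(0)\Psi}$ does not change $\kappa$. So we normalize $\Phi(0)=\Psi(0)=0$ and $\Phi'(0)=\Psi'(0)$. The marginal conditions make $\Phi,\Psi$ smooth.

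Take $(\log\Phi',\log\Psi')\in C^1\times C^1$ and $c\in\mathbb R$ as unknowns, and consider the equations
$$\log\int\kappa\,d\nu=c,\qquad\log\int\kappa\,d\mu=-c.$$
Comparing total masses forces $c=0$. The left sides form a map whose derivative is the identity plus a compact operator. The map and its derivative are jointly continuous in the unknowns and the data. So the linearized system is Fredholm of index zero, and it is injective by Lemma 4.1. The implicit function theorem gives a locally unique continuous branch through each solution.

Suppose first that $\nu\ge\varepsilon\,\mathrm{Leb}$. Every solution then has $t\iint\kappa\,dx\,dy\le t/\varepsilon$. The cross-ratio of $\kappa$ over a rectangle is $\exp(2t\iint\kappa)$, so $\log\kappa$ is bounded as in Lemma 3.3(1). Also $1-t\Phi\Psi\ge e^{-t/\varepsilon}$. Hence the solutions with $t\le T$ form a compact set, and their number does not depend on $t$. At $t=0$ this number is one.

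For general $\nu$, two solutions would persist for $(1-\varepsilon)\nu+\varepsilon\,\mathrm{Leb}$ with $\varepsilon$ small. This is impossible. $\square$

## 5. General asymptotic analysis

### 5.1. A priori bounds

**Lemma 5.1.** *If $0<\tau\le n/4$, then $X(\mathbf m)\le2\log2$.*

*Let $\mu,\nu$ be arbitrary, let $T>0$, and let a point of $Q$ be solid or not aligned. Then it has a neighborhood $O$ such that, for some $\varepsilon>0$, the mass $\rho_{\mathbf m}(O)$ is bounded over $\mathbf m\in\mathcal U_\varepsilon$ and $0<\tau\le Tn$.*

*Proof.* Let $U=[x_1,x_2]$ and $V=[y_1,y_2]$. We have $\partial_yW_k=W_k\int_x^{a_k}\theta\kappa$. So the $y$-derivative of (3.3) writes $\tau$ as $\theta\kappa$ plus the nonnegative terms $\partial_yW_k/(a_k-x)$. Integrating over $V$ at $x=x_1$ gives
$$\big(1-e^{-\rho(U\times V)}\big)\,\frac1n\sum_{a_k\ge x_2}\frac{W_k(x_1,y_2)}{a_k-x_1}\le T|V|.\tag{5.1}$$
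The two symmetries give three more versions of this inequality.

For $a_k\ge x_2$ we have $W_k(x_1,y_2)\ge e^{\rho(U\times V)}\frac1n\sum_{b_j\le y_1}\pi_{kj}$. By (3.2), the four versions of (5.1) imply
$$\big(e^{\rho(U\times V)}-1\big)D\le T\min(|U|,|V|),\tag{5.2}$$
where $D$ is either $\nu_{\mathbf m}[0,y_1]-\mu_{\mathbf m}[0,x_2)$ or $\mu_{\mathbf m}[0,x_1]-\nu_{\mathbf m}[0,y_2)$. This settles points that are not aligned.

Now take $V=[y_1,1]$. For $a_k\ge x$ we have $W_k(x,1)\ge1$. For $a_k\le x$, both in $U$, we have $W_k(x,y_1)\ge e^{-\rho(U\times[0,y_1])}$. Split $U$ into $U_-$ and $U_+$ at a median of the restriction of $\mu_{\mathbf m}$ to $U$. Apply (5.1) to $U_-$ and its reflection to $U_+$. This gives
$$1-e^{-\rho(U_\pm\times V)}\le2T\,e^{\rho(U\times[0,y_1])}\,\frac{|U||V|}{\mu_{\mathbf m}(U)}.\tag{5.3}$$
With $U=V=[0,1]$ and $T=1/4$, this proves the first claim.

In case (a), suppose by symmetry that $\int|x-s|^{-1}d\mu(s)=\infty$. Take $V=[0,1]$ and let $U$ be a short interval around $x$. If $x$ is an atom, use (5.3). Otherwise the integral diverges on one side of $x$, and we use (5.1) or its reflection.

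In case (b), suppose $x=y=1$ and $\mu\{1\}=0$. Take $U=[1-\ell,1]$ with $\mu\{1-\ell\}=0$, and $V=[1-d,1]$ with $cd^{3/2}=2(\mu(U)+\ell)$. For small $\varepsilon$, inequality (5.2) gives $\rho(U\times[0,1-d])\le\log(1+T)$. The right side of (5.3) is then $O(\ell d/\mu(U))=O(\ell^{1/6})$. This is below $1/2$ for small $\ell$. $\square$

### 5.2. Real couplings

The next theorem also allows arbitrary $\mu,\nu$. Its marked points are needed only in Proposition 5.3.

**Theorem 5.2.** *Let $\mathbf m_s$ have sizes $n_s\to\infty$ and empirical measures tending to $\mu,\nu$. Let $\tau_s\ge0$ and $\tau_s/n_s\to t$. Mark $o(n_s)$ points of the second multiset of $\mathbf m_s$.*

*Suppose there is $M$ such that, for each $R$ and all large $s$, we have $X\le M$ on all configurations of $B_R(\mathbf m_s)$ that lack at most four marked points. Then $\mathrm P(\mu,\nu,t)$ is solvable, and $\kappa_{\mathbf m_s}\to\kappa_t$ uniformly on $Q$.*

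*Proof. Step 1: limiting families.* Put $\Sigma=\operatorname{supp}\mu\times\operatorname{supp}\nu$. Consider finite sums $\xi=\sum e_i-\sum e_j'$ with $e_i\in Q$ and $e_j'\in\Sigma$, viewed as pairs of signed measures on $[0,1]$. Form $\mathbf m_s+\xi$ by adding the $e_i$ and deleting unmarked points that converge to the coordinates of the $e_j'$.

By Lemma 3.3, $\log\kappa_{\mathbf m_s+\xi}(e)$ is bounded by $2M$ and uniformly Lipschitz in $e$ and in each added or deleted point. The proof of that lemma deletes at most four marked points. So along a subsequence $\kappa_{\mathbf m_s+\xi}(e)\to k_\xi(e)$, independently of the choices made.

Write $\delta_ef_\xi=f_{\xi+e}-f_\xi$. The limit has three properties.

**(L1)** For $x\in[0,1]$ and $x_0\in\operatorname{supp}\mu$, we have $\int k_{\xi-(x_0,y)}(x,y)\,d\nu(y)=1$. The same holds with the variables exchanged.

To see this, apply (3.2) after replacing the point $x_0$ by $x$. Marked points, added points and points away from the support contribute $o(1)$.

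**(L2)** $\delta_e^2\log k_\xi(e')=\delta_{e'}^2\log k_\xi(e)$.

Before the limit, both sides equal $\delta_e^2\delta_{e'}^2\log J$.

**(L3)** For $e_0=(x_0,y_0)$, put $K_\xi=\int_{x_0}^x\int_{y_0}^yk_\xi$ and $E_\xi=(1-e^{-tK_\xi})/t$, read as $K_\xi$ if $t=0$. Then the cross-ratio of $E_\xi/((x-x_0)(y-y_0))$ over any rectangle is $\exp\big(t\iint(k_{\xi+e_0}-k_\xi)\big)$.

This is (3.1).

Let $\mathcal S$ be the set of all families with these properties, bounds and Lipschitz constants. It is compact and invariant under shifts of $\xi$ by $e\in Q$ and by $-e$ for $e\in\Sigma$.

*Step 2: stationary families.* Call $k$ stationary if $k_\xi=k_0$ for all $\xi$ in the group generated by $\Sigma$. In that case (L3) with $e_0\in\Sigma$ gives $E_0=\Phi(x)\Psi(y)$, where $\Phi,\Psi\in C^1$. Then $k_0=\partial_x\partial_yK_0$ has the form (1.1). By (L1) it solves $\mathrm P(\mu,\nu,t)$, so it equals $\kappa_t$ by Proposition 4.2.

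*Step 3: a minimum principle.* For $e\in\Sigma$ put $p_\xi(e)=k_{\xi-e}(e)$. By (L1), $\iint p_\xi\,d\mu\,d\nu=1$ for every $\xi$. Fix $e'\in Q$ and put
$$\phi_\xi=\log k_\xi(e'),\qquad\alpha=\log\frac{p_\xi}{p_{\xi+e'}},\qquad\beta=\log\frac{p_{\xi+2e'}}{p_{\xi+e'}}.$$
By (L2), $\alpha(e)+\beta(e)=\phi_{\xi+e}+\phi_{\xi-e}-2\phi_\xi$. With $h(s)=e^s-1-s\ge0$, we obtain
$$\iint p_{\xi+e'}(e)\,(\phi_{\xi+e}+\phi_{\xi-e}-2\phi_\xi)\,d\mu\,d\nu=-\iint p_{\xi+e'}\,(h(\alpha)+h(\beta))\,d\mu\,d\nu\le0.\tag{5.4}$$

Take any nonempty compact subset of $\mathcal S$ that is invariant under the shifts $\pm e$, $e\in\Sigma$. By (5.4), the families minimizing $k_0(e')$ on it form a subset with the same properties. Repeating this along a dense sequence of points $e'$ and intersecting, we find a stationary family in any such subset.

In particular $\kappa_t$ exists, and the minimum of $k_0(e')$ over $\mathcal S$ is $\kappa_t(e')$. Hence $k_\xi\ge\kappa_t$ for all $k\in\mathcal S$ and all $\xi$.

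Since $p_\xi$ and $\kappa_t$ have the same integral, $p_\xi=\kappa_t$ on $\Sigma$. So $\alpha=\beta=0$, and (5.4) is an equality. The same argument now applies to the maximum of $k_0(e')$, and gives $k_0=\kappa_t$. $\square$

**Proof of Theorem 1.2(1).** Lemma 5.1 and the compactness of $Q$ bound $X$ on some $\mathcal U_\varepsilon$, for any given $T$. Theorem 5.2 then gives a solution for every $t$. $\square$

From now on the Assumption is in force. The next result bounds $X$ even when gaps of $\mu$ and $\nu$ face each other. We fill the gaps with a few extra points and then remove these one at a time.

**Proposition 5.3.** *For $T<t_c$ there is $\varepsilon>0$ such that $X(\mathbf m)$ is bounded over $\mathbf m\in\mathcal U_\varepsilon$ and $0<\tau\le Tn$.*

*Proof.* Fix $T'\in(T,t_c)$ and put $M^*=1+\max_{t\le T'}t\iint\kappa_t\,dx\,dy$. All configurations below satisfy $\tau\le T'n$. By Lemma 5.1 there is $\eta>0$ such that $\rho_{\mathbf m}\{y\notin[\eta,1-\eta]\}$ is bounded on some $\mathcal U_{\varepsilon_1}$. Marked points will lie in $[\eta,1-\eta]$.

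*Removing one marked point.* We claim that there are $R$ and $\varepsilon_2$ with the following property. Let $\mathbf m\in\mathcal U_{\varepsilon_2}$ have at most $\varepsilon_2n$ marked points. Suppose $X\le M^*$ on all configurations of $B_R(\mathbf m)$ that keep every marked point. Then $X\le M^*$ also after deleting from $\mathbf m$ one pair containing a marked point.

Let $(a;b)$ be a nearby configuration lacking $j\le5$ marked points. Restore them, and delete instead $j$ points of $(1-\eta,1]$ to get $b^-$, or $j$ points of $[0,\eta)$ to get $b^+$. Such points exist because $0,1\in\operatorname{supp}\nu$. The function
$$\Theta(\cdot)=\log J(a\cup\{1\};\cdot)-\log J(a\cup\{0\};\cdot)$$
increases in each variable, by (3.1). Therefore
$$X(a;b)=\Theta(b\cup\{1\})-\Theta(b\cup\{0\})\le\Theta(b^+\cup\{1\})-\Theta(b^-\cup\{0\})\le(j+1)M^*.$$
For the last step, move $j+1$ unmarked points one at a time. Each move changes $\Theta$ by at most the value of $X$ at a configuration that keeps every marked point.

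If the claim failed along sequences $R\to\infty$ and $\varepsilon_2\to0$, then Theorem 5.2 would apply with $M=6M^*$ to the configurations after the deletion. Along a subsequence it gives $X\to t\iint\kappa_t\le M^*-1$, a contradiction.

*The starting configurations.* Choose $r>0$ small, then $0<\sigma<r/(2R)$, and then $\varepsilon$ small. Given $\mathbf m\in\mathcal U_\varepsilon$, add $\lfloor\sigma n\rfloor$ pairs whose second coordinates are marked and equally spaced in $[\eta,1-\eta]$.

We show that, for large $n$, every configuration within distance $rn$ of the result that keeps all marked points has $X\le M^*$. Any limit $(\mu',\nu')$ of such configurations is close to $(\mu,\nu)$. The measure $\nu'$ dominates a multiple of Lebesgue measure on $[\eta,1-\eta]$, so all of $[0,1]\times[\eta,1-\eta]$ is solid for $(\mu',\nu')$. By Lemma 5.1 and the choice of $\eta$, the quantity $X$ is bounded near $(\mu',\nu')$.

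Theorem 5.2, with no marks, gives convergence to the solution of $\mathrm P(\mu',\nu',t)$. By Proposition 4.2 this solution is uniformly close to $\kappa_t$ if $r$ and $\varepsilon$ are small. The bound $X\le M^*$ follows.

*Induction.* Delete the added pairs one by one. By the claim, each deletion preserves the bound $X\le M^*$ on the corresponding ball, with the radius reduced by $R$. The total loss is at most $\sigma nR<rn/2$. Hence $X(\mathbf m)\le M^*$. $\square$

### 5.3. Complex couplings

Fix $T<t_c$. Call $(\mathbf m,\tau)$ *$\varepsilon$-admissible* if $\tau\ge0$, $n\ge1/\varepsilon$, and either $\tau\le\varepsilon n$, or $\mathbf m\in\mathcal U_\varepsilon$ and $\tau\le Tn$.

By Lemma 5.1 and Proposition 5.3, every sequence of $\varepsilon_s$-admissible pairs with $\varepsilon_s\to0$ has a subsequence to which Theorem 5.2 applies. In the first alternative the limiting measures are arbitrary and $t=0$.

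We compare the couplings $\tau$ and $\tau e^{i\varphi}$. Call $\mathbf m$ *$\delta$-good at angle $\varphi$* if, for all $e\in Q$:

- the values $J(\mathbf m)$, $J(\mathbf m+e)$, $J(\mathbf m+2e)$ at coupling $\tau e^{i\varphi}$ are nonzero;
- the ratio of $\kappa_{\mathbf m}(e)$ at the two couplings is $e^{\lambda_{\mathbf m}(e)}$ with $|\lambda_{\mathbf m}(e)|\le\delta$.

**Lemma 5.4.** *There exist $\delta,\varepsilon\in(0,1)$ and $R$ with the following property. Let $(\mathbf m,\tau)$ be $\varepsilon$-admissible and $\tau|e^{i\varphi}-1|\le\varepsilon n$. If all of $B_R(\mathbf m)$ is $\delta$-good at angle $\varphi$, then $\mathbf m$ is $\delta/2$-good at that angle.*

*Proof.* Otherwise take counterexamples with $\delta=1/s$, $\varepsilon=1/s^2$ and $R=s$. Along a subsequence, $\kappa_{\mathbf m_s+\xi}$ at the real coupling tends to $\kappa_t$ for every $\xi$.

Subtracting the formulas of Lemma 3.3(2) for the two couplings shows that $s\lambda_{\mathbf m_s+\xi}(e)$ is uniformly Lipschitz in $e$ and in each added or deleted point. So it has a subsequential limit $\ell_\xi(e)$, with $|\ell|\le1$ and $\ell_0\not\equiv0$.

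Subtract also the identities (3.1) and (3.2) for the two couplings. The two values of $\theta$ differ by $O(s^{-2})$. Hence $\ell$ satisfies the linearizations of (L1)–(L3) at the constant family $\kappa_t$:

- $\int\kappa_t(x,y)\,\ell_{\xi-(x_0,y)}(x,y)\,d\nu(y)=0$, and symmetrically;
- $\delta_e^2\ell_\xi(e')=\delta_{e'}^2\ell_\xi(e)$;
- the mixed difference of $\dot E_\xi/E$ over a rectangle is $t\iint\kappa_t(\ell_{\xi+e_0}-\ell_\xi)$.

In the last relation $K,E$ are formed from $\kappa_t$, and $\dot E_\xi=e^{-tK}\int_{x_0}^x\int_{y_0}^y\kappa_t\ell_\xi$.

These relations have real coefficients, so it suffices to treat real $\ell$. The first two give
$$\iint\kappa_t(e)\,\big(\ell_{\xi+e}(e')+\ell_{\xi-e}(e')-2\ell_\xi(e')\big)\,d\mu\,d\nu=0.$$
Consider all solutions with the given bound and Lipschitz constant. As in Step 3 above, the maximum and minimum of $\ell_0(e')$ over this set are attained at stationary families.

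For a stationary family, the third relation with $e_0\in\Sigma$ makes $\dot E_0/E$ a function of $x$ plus a function of $y$. Since $E=\Phi\Psi$, this means $\dot E_0=\dot\Phi\Psi+\Phi\dot\Psi$ with $\dot\Phi,\dot\Psi\in C^1$. So $\kappa_t\ell_0$ is a first variation of (1.1) with zero marginals. It vanishes by Lemma 4.1. Hence $\ell_0\equiv0$ for every solution, a contradiction. $\square$

**Proposition 5.5.** *There is $\eta_0>0$ such that $J(\mathbf m)\ne0$ for $|\tau|<\eta_0n$, for all configurations of large size. For $T<t_c$ there are $\varepsilon>0$ and a complex neighborhood $\Omega$ of $[0,T]$ such that $J(\mathbf m)\ne0$ whenever $\mathbf m\in\mathcal U_\varepsilon$ and $\tau/n\in\Omega$.*

*Proof.* Take $\delta,\varepsilon,R$ from Lemma 5.4, applied to some $T'\in(T,t_c)$. Decrease $\varepsilon$ so that $\log\kappa$ is bounded on admissible pairs.

*One step.* Suppose all of $B_3(\mathbf m)$ is admissible and $\delta/2$-good at angle $\varphi_0$. At that angle the entries of $\pi$ and the cross-ratios of $u$ and $v$ are bounded, both for $\mathbf m$ and for each $\mathbf m+e$.

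Now vary $\varphi$. As long as $J\neq0$ and $\log u$, $\log v$ have changed by at most $1$, these quantities stay bounded. The system (3.4) then gives $|\partial_\varphi\log u|+|\partial_\varphi\log v|\le Cn$. By (3.2), $\partial_\varphi^2\log J$ stays bounded too, so $J$ cannot reach zero.

Since $\kappa_{\mathbf m}(e)=u_{\mathbf m+e}(e)/u_{\mathbf m}(e)$, there is $c>0$ such that $\mathbf m$ is $\delta$-good for $|\varphi-\varphi_0|\le c/n$.

*Iteration.* Alternate this step with Lemma 5.4. Each round advances the angle by order $1/n$ and reduces the radius of the ball by $R+3$. We obtain $c_1>0$ with the following property, for $r\le1/2$ and large $n$. If all of $B_{rn}(\mathbf m)$ is admissible and $\delta/2$-good at $\varphi_0$, then $\mathbf m$ is $\delta/2$-good for $|\varphi-\varphi_0|\le c_1r$. This requires $\tau|e^{i\varphi}-1|\le\varepsilon n/2$ along the way.

At angle $0$ every configuration is good. For $\mathbf m\in\mathcal U_{\varepsilon/2}$ of large size and small fixed $r$, we get a zero-free sector $|\tau|\le T''n$, $|\arg\tau|<\eta$, with $T<T''<T'$.

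For the disc, take $r=1/2$ and use induction on $j$. Every large configuration with $\tau\le2^{-j-2}\varepsilon n$ is $\delta/2$-good for $|\varphi|\le jc_1/2$. Finitely many steps cover the full circle. The union of the disc and the sector is $\Omega$. $\square$

### 5.4. The expansion

Let $\Omega$ be a bounded simply connected domain containing $0$, such that $J(\mathbf m)\ne0$ for $\tau/n\in\Omega$ and $\mathbf m\in\mathcal U_\varepsilon$. Let $\chi$ map the unit disc conformally onto $\Omega$, with $\chi(0)=0$. Expand
$$n^{-2}\log J(\mathbf m)\big|_{\tau=n\chi(w)}=\sum_{d\ge1}c_d(\mathbf m)\,w^d.$$

The real part of this function is at most $\sup_\Omega|t|$. Carathéodory's inequality gives $|c_d|\le C$ on $\mathcal U_\varepsilon$. The zero-free disc in Proposition 5.5 gives $|c_d|\le C^d$ for all large configurations.

We use the character expansion
$$J=\sum_{\ell(\lambda)\le n}\frac{\tau^{|\lambda|}s_\lambda(a)s_\lambda(b)}{\prod_{\square\in\lambda}(n+c(\square))}.$$
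For $n\ge d$ it gives $c_d(\mathbf m)=\mathcal R_d(n^{-2};\mu_{\mathbf m},\nu_{\mathbf m})$, with $\mathcal R_d$ the rational function from Section 1.1 rewritten in the variable $w$.

Put $\Pi_d(z)=\prod_{c=1}^{d-1}(1-c^2z)^d$, which clears the denominators. Then $\Pi_d\mathcal R_d$ is a polynomial in $z$ of degree at most $d^2$. It has degree at most $d$ in the moments of each measure.

**Lemma 5.6.** *If $\mu',\nu'$ are probability measures on $[0,1]$ within $\varepsilon/2$ of $\mu,\nu$, then $|\mathcal R_d(z;\mu',\nu')|\le C$ for $|z|\le c\,d^{-32}$.*

*Proof.* Sample $\ell$ independent points from each of $\mu'$ and $\nu'$, and repeat every point $k$ times. The expectation of a product of empirical moments is a polynomial in $1/\ell$. Its constant term is the product of the moments of $\mu',\nu'$. Hence, for $\ell\ge d$,
$$\Pi_d\big((k\ell)^{-2}\big)\,\mathbb E\,c_d=Y\big(1/\ell,(k\ell)^{-2}\big),$$
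where $Y$ is a polynomial with $Y(0,z)=\Pi_d(z)\mathcal R_d(z;\mu',\nu')$.

The sample lies outside $\mathcal U_\varepsilon$ with probability at most $Ce^{-c\ell}$. So the polynomial $Y(\alpha,\alpha^2\beta^2)$ is bounded by $C$ at the points $(1/\ell,1/k)$ with $\ell\ge Cd$ and $k\ge1$. Its degree in each variable is at most $D=4d^2$.

Let $P$ be a polynomial of degree at most $D$ with $|P(1/j)|\le C$ for all $j\ge j_0$, where $j_0\ge4D^2$. On $[0,1/j_0]$, Markov's inequality gives $\|P'\|\le2D^2j_0\|P\|$. The points $1/j$ are spaced by at most $j_0^{-2}$, so $\|P\|\le2C$. Taylor's formula then gives $|P(\zeta)|\le2C\exp(2D^2j_0|\zeta|)$ for complex $\zeta$.

Applying this in both variables bounds $Y(\alpha,\alpha^2\beta^2)$ for $|\alpha|,|\beta|\le\varrho=cd^{-8}$. Thus $Y(\alpha,z)$ is bounded for $|\alpha|=\varrho$ and $|z|\le\varrho^4$. The maximum principle bounds $Y(0,z)$. Finally, $|\Pi_d(z)|\ge1/2$ for such $z$. $\square$

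**Proof of Theorem 1.1.** Take $\Omega$ from Proposition 5.5. Write $\mathcal R_d(z;\mu_N,\nu_N)=\sum_gr_{d,g}z^g$. By Lemma 5.6, $|r_{d,g}|\le C(Cd^{32})^g$ for large $N$. So the series
$$F_g(\chi(w);\mu_N,\nu_N)=\sum_dr_{d,g}w^d$$
converges in the unit disc. It tends to $F_g(\chi(w);\mu,\nu)$ locally uniformly, by dominated convergence.

For every $d$,
$$\Big|c_d-\sum_{g<L}r_{d,g}N^{-2g}\Big|\le C_L\,(d^{32}N^{-2})^L.$$
When $d^{32}N^{-2}$ is small, this is the Taylor remainder of $\mathcal R_d$. Otherwise it follows from $|c_d|\le C$ and the bounds on $r_{d,g}$. Multiplying by $w^d$ and summing proves the expansion on compact subsets of $\Omega$.

By Theorem 5.2, $\pi_{ij}-\kappa_t(a_i,b_j)\to0$ uniformly. So (3.2) gives (1.2). $\square$

**Proof of Theorem 1.2(2).** Suppose there is no such sequence. By Proposition 5.5, there are then $\varepsilon>0$ and a neighborhood $\Omega$ of $[0,t_c]$ that is zero-free on $\mathcal U_\varepsilon$. We may take $\Omega$ bounded and simply connected, so Lemma 5.6 applies.

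Along a segment from $\mu'$ towards a point mass, $\mathcal R_d$ is a polynomial of degree at most $d$, and likewise for $\nu'$. Markov's inequality bounds its mixed second derivatives in the two measures by $Cd^4$ near $(\mu,\nu)$.

The quantity $X(\mathbf m)$ is a mixed second difference of $\log J$ at size $n+1$, in which each measure moves by $(\delta_1-\delta_0)/(n+1)$. So its coefficient of $w^d$ is $O(d^4)$ for $d\le cn^{1/16}$. For larger $d$ it is $O(n^2)=O(d^{32})$.

Hence $X$ is bounded near $(\mu,\nu)$ for $\tau/n$ in compact subsets of $\Omega$. Theorem 5.2 now solves Problem P on $[0,t_c]$, and Proposition 4.2 extends the solution beyond $t_c$. This is a contradiction. $\square$

## 6. Representation-theoretic applications

Affine changes of $A_N$ and $B_N$ rescale $t$ and add an explicit linear term to $F_0$. So Theorem 1.1 applies to spectra in any bounded intervals.

**Corollary 6.1.** *Let $f$ be nonincreasing and piecewise Lipschitz on $[0,1]$, and continuous at $0$ and $1$. Let $\lambda=\lambda(N)$ be signatures with*
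$$\frac1N\sum_j\Big|\frac{\lambda_j}N-f\Big(\frac jN\Big)\Big|\to0,\qquad\frac{\lambda_1}N\to f(0),\qquad\frac{\lambda_N}N\to f(1).$$
*Let $x_1,\dots,x_N$ lie in a fixed compact subset of $(0,\infty)$. Let $\mu_N$ and $\nu_N$ be the empirical measures of the numbers $\log x_i$ and $(\lambda_j+N-j+\frac12)/N$, and suppose $\mu_N\to\mu$.*

*Assume that $\int|p-p'|^{-1}d\mu(p')=\infty$ whenever $f$ jumps at $s$ and $p$ is a $(1-s)$-quantile of $\mu$. This is automatic if all but $o(N)$ of the $x_i$ equal $1$. Then, for every $L$,*
$$\log S_\lambda(x)=\sum_{g<L}N^{2-2g}F_g(1;\mu_N,\nu_N)-\frac{N^2}2\iint\log\frac{e^p-e^{p'}}{p-p'}\,d\mu_N(p)\,d\mu_N(p')+O(N^{2-2L}).$$

*Proof.* Compare Weyl's character formula with the Harish-Chandra formula. This shows that $\log S_\lambda(x)$ equals $\log I_N(1)$ minus the double integral term. The shift by $\frac12$ cancels the diagonal terms.

The measures $\nu_N$ converge to the law $\nu$ of $f(s)+1-s$ for uniform $s$. Its support is a finite union of intervals, on which its density is bounded below. So every point $(p,y)$ with $y\in\operatorname{supp}\nu$ is solid. An aligned point with $y$ in a gap is solid by hypothesis.

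The extreme points of $\nu_N$ converge to the ends of $\operatorname{supp}\nu$. After affine changes depending on $N$, the Assumption therefore holds and the coupling converges. Theorem 1.2(1) gives $t_c=\infty$, and Theorem 1.1 applies. $\square$
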